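\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,dsfont,etoolbox}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcounter{step}
\newcommand{\proofstep}{\par\smallskip\refstepcounter{step}\noindent{\bf Step~\thestep.\space}\ignorespaces}
\AtBeginEnvironment{proof}{\setcounter{step}{0}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\1}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dG}{{\rm d}\Gamma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}

\title[Derivation of Thomas-Fermi-Dirac-von Weizs\"acker theory]{Derivation of Thomas-Fermi-Dirac-von Weizs\"acker theory from many-body quantum mechanics}
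\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Thomas-Fermi-Dirac-von Weizs\"acker functional from the Schr\"odinger theory of electrons. For a fixed density profile in the Thomas-Fermi scaling, it agrees with the exact Levy-Lieb functional up to an error which is smaller than both the exchange correction and the gradient correction. The gradient coefficient is one ninth of von Weizs\"acker's value, as predicted by Kirzhnits in 1957. Apart from regularity, we assume only that the closed geodesics of the metric $\rho^{2/3}{\rm d}x^2$ have measure zero. This holds generically, and the expansion can fail without it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Systems with many electrons are usually described by their density rather than by their wave function. In principle nothing is lost in this way. Following Levy \cite{Levy} and Lieb \cite{Lieb83}, one assigns to a density $\varrho\ge0$ with $\int\varrho=N$ the least energy of the states that produce it,
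\[
F(\varrho)=\inf\Big\{\langle\Psi,(H_0+W)\Psi\rangle:\ \Psi\in\textstyle\bigwedge^N H^1(\R^3;\C^2),\ \varrho_\Psi=\varrho\Big\},
\]
where
\[
H_0=-\frac12\sum_{i=1}^N\Delta_{x_i},\qquad W=\sum_{i<j}\frac1{|x_i-x_j|}.
\]
The ground state energy in an external potential $V$ is the infimum of $F(\varrho)+\int V\varrho$. However, $F$ is not explicit, and one of the oldest problems of density functional theory is to justify the formulas used in its place.

This paper concerns the Thomas-Fermi-Dirac-von Weizs\"acker (TFDW) theory, in which $F(\varrho)$ is replaced by $\cE(\sqrt\varrho)$, with
\[
\cE(u)=\int_{\R^3}\Big(c_{\rm TF}|u|^{10/3}-c_{\rm D}|u|^{8/3}+c_{\rm W}|\nabla u|^2\Big)+D(|u|^2,|u|^2)
\]
and $D(f,f)=\frac12\iint f(x)f(y)|x-y|^{-1}\dd x\dd y$. The minimizers of this model have been studied in depth. Nam and Van Den Bosch \cite{NamBos} showed that small nuclear charges cannot bind many electrons. The ionization conjecture was then proved for TFDW atoms \cite{FraNamBos} and molecules \cite{ChenWu,Wu}, and a proof in the Schr\"odinger theory has been given in \cite{OpenAI}. The TFDW results hold for arbitrary positive constants. They leave open the underlying question: does $\cE$ approximate $F$ accurately enough for its two correction terms to be meaningful?

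The electron gas suggests the values of $c_{\rm TF}$ and $c_{\rm D}$, but several values of $c_{\rm W}$ are in use. Von Weizs\"acker proposed $1/2$, Kirzhnits \cite{Kirzhnits} found $1/18$ by a formal expansion, and a third value reproduces the Scott correction of point nuclei \cite{Lieb81}. We take
\begin{equation}\label{eq:constants}
c_{\rm TF}=\frac3{10}(3\pi^2)^{2/3},\qquad c_{\rm D}=\frac34\Big(\frac3\pi\Big)^{1/3},\qquad c_{\rm W}=\frac1{18}.
\end{equation}

When the \emph{potential} is fixed, corrections of this order are understood. Fefferman and Seco \cite{FefSec} derived the Dirac and Schwinger terms in the energy of an atom. Bach \cite{Bach} and Graf and Solovej \cite{GraSol} established the exchange term by correlation estimates. Helffer and Robert \cite{HelRob} expanded eigenvalue sums for smooth potentials to the relevant order. By duality such results can give lower bounds on $F$, but they do not produce states with a prescribed density.

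When the \emph{density} is fixed, the Thomas-Fermi term is known to be the leading one \cite{GotNam}. The estimates of \cite{Nam18,LLS20,SeiSol} bound the kinetic energy by $1\pm\eps$ times its Thomas-Fermi value, with a gradient error whose constant diverges as $\eps\to0$. The resulting remainders are of larger order than the gradient correction itself. To our knowledge the prediction of Kirzhnits has not been proved for the exact functional; see \cite{LLS23} for a review.

We fix a profile $\rho\ge0$ with $\int\rho=1$, which is smooth and positive on an open set $\Omega\subset\R^3$ and vanishes outside $\Omega$. We use two assumptions.

\medskip
\noindent{\bf (A1)} There is a function $\ell:\Omega\to(0,\infty)$ with Lipschitz constant at most $1/2$ such that $B(x,\ell(x))\subset\Omega$ for all $x\in\Omega$, and
\[
|\partial^\alpha\rho|\le C_\alpha\,\rho\,\ell^{-|\alpha|}\quad\text{for all }\alpha,\qquad \int_\Omega\rho\,\ell^{-2}<\infty .
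\]

\noindent{\bf (A2)} The initial data $(x,\omega)\in\Omega\times\sS^2$ of the closed geodesics of the metric $\rho^{2/3}{\rm d}x^2$ form a set of measure zero.
\medskip

Assumption (A1) implies $\sqrt\rho\in H^1(\R^3)$. It allows Gaussian tails, cusps such as $e^{-|x|}$ (with $\Omega=\R^3\setminus\{0\}$), and compactly supported profiles such as $(1-|x|^2)_+^s$ with $s>1$. The geodesics in (A2) are the classical trajectories at the Fermi level. Our main theorem is the following.

\begin{theorem}[Derivation of TFDW theory]\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}, and let $\rho_N(x)=N^2\rho(N^{1/3}x)$. Then, with the constants \eqref{eq:constants},
\[
F(\rho_N)=\cE(\sqrt{\rho_N})+o(N^{5/3})\qquad\text{as }N\to\infty .
\]
The same holds if mixed states are allowed in the definition of $F$.
\end{theorem}

The scaling is that of a large atom. The Thomas-Fermi and direct terms are of order $N^{7/3}$, and each of the two corrections is of exact order $N^{5/3}$. The corrections behave differently under dilations of $\rho$, so no other constants would do.

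The core of the proof is a statement about the kinetic energy functional
\[
T(\varrho)=\inf\big\{\Tr(-\tfrac12\Delta\gamma):\ 0\le\gamma\le1\text{ on }L^2(\R^3;\C^2),\ \varrho_\gamma=\varrho\big\}.
\]

\begin{theorem}[Gradient correction]\label{thm:kinetic}
Assume {\rm(A1)} and {\rm(A2)}. Then
\[
T(N\rho)=c_{\rm TF}N^{5/3}\int\rho^{5/3}+\frac N{18}\int|\nabla\sqrt\rho|^2+o(N).
\]
The infimum of $\langle\Psi,H_0\Psi\rangle$ over wave functions with density $N\rho$ has the same expansion.
\end{theorem}

The main difficulty is the upper bound, where the density has to be matched exactly at a cost $o(N)$. We start from the Fermi sea of a Schr\"odinger operator. Its density has a relative error $O(N^{-1/3})$, which oscillates on the scale of the wavelength. We remove this error by a change of variables. The cost is $O(N)$ in general, because the first variation of the energy cancels. Under (A2) the density error is $o(N^{-1/3})$ in $L^2$, and the cost becomes $o(N)$. Changes of variables have been used before to impose a density \cite{BokGre}; we construct ours by Moser's method \cite{Moser}.

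Assumption (A2) is the non-periodicity condition familiar from two-term Weyl asymptotics \cite{DuiGui}. It is generic, and it cannot simply be dropped.

\begin{theorem}[Role of closed geodesics]\label{thm:closed}
{\rm(i)} Gaussian profiles satisfy {\rm(A1)} and {\rm(A2)}. If $\rho$ satisfies {\rm(A1)} and $\eps>0$, there is a smooth $\varphi$ with $\ell^{|\alpha|}|\partial^\alpha\varphi|\le\eps$ for $|\alpha|\le1/\eps$ such that $e^\varphi\rho/\int e^\varphi\rho$ satisfies {\rm(A1)} and {\rm(A2)}.

\noindent{\rm(ii)} For $\rho=c(1-|x|^2)_+^{3/2}$, which satisfies {\rm(A1)}, we have
\[
\limsup_{N\to\infty}\frac{T(N\rho)-c_{\rm TF}N^{5/3}\int\rho^{5/3}}{N\int|\nabla\sqrt\rho|^2}\ge\frac5{54}>\frac1{18},
\]
and the conclusion of Theorem \ref{thm:main} is false.
\end{theorem}

Our trial states are superpositions of Slater determinants, and we do not treat the infimum over single determinants. The Thomas-Fermi density of a point nucleus is not covered either, since its gradient term is infinite.

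\subsection*{Outline of the paper}
Section \ref{sec:general} localizes the kinetic energy and states the local Weyl law, whose proof is in the appendix. The change of variables is carried out in Section \ref{sec:density}. Section \ref{sec:loops} deals with the classical flow, and Section \ref{sec:kinetic} proves the expansion of $T$. Section \ref{sec:exchange} contains the many-body estimates. Theorems \ref{thm:main} and \ref{thm:closed} are proved in Sections \ref{sec:main} and \ref{sec:closed}.

\section{General estimates}\label{sec:general}

Until Section \ref{sec:exchange} we work on $L^2(\R^3)$, without spin. We put
\[
\hbar=N^{-1/3},\quad n=\tfrac12\rho,\quad U=(6\pi^2n)^{2/3},\quad G=\tfrac25Un,\quad h=-\hbar^2\Delta-U,
\]
and we write $\Tr_\hbar=\hbar^3\Tr$ and $n_\gamma(x)=\hbar^3\gamma(x,x)$. Averaging over spin shows that $T(N\rho)=\hbar^{-5}\cT$, where
\[
\cT=\inf\big\{\Tr_\hbar(-\hbar^2\Delta\gamma):\ 0\le\gamma\le1,\ n_\gamma=n\big\}.
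\]
The expansion in Theorem \ref{thm:kinetic} is therefore equivalent to
\begin{equation}\label{eq:goal}
\cT-\int Un=-\int G+\frac{\hbar^2}9\int|\nabla\sqrt n|^2+o(\hbar^2).
\end{equation}

\begin{definition}[Localization functions]
By \cite[Theorem 1.4.10]{Hor83} there is a locally finite family of balls $B_j=B(x_j,\ell_j/2)$, $j\ge1$, with $\ell_j=\ell(x_j)$ and bounded overlap, and there are functions $\psi_j\in C_c^\infty(B(x_j,\ell_j/4))$ with $\sum\psi_j^2=1$ on $\Omega$ and $|\partial^\alpha\psi_j|\le C_\alpha\ell_j^{-|\alpha|}$. On $B_j$ both $n$ and $\ell$ are comparable to their values at $x_j$. For an integer $L\ge0$ set
\[
\Lambda=\sum_{j>L}\psi_j^2,\qquad\theta_0=\cos(\pi\Lambda/2),\qquad\theta_j=\sin(\pi\Lambda/2)\,\psi_j\quad(j\ge1).
\]
Then $\theta_0\in C_c^\infty(\Omega)$, $\sum_{j\ge0}\theta_j^2=1$ on $\Omega$, and $\theta_0=1$ on any given compact subset of $\Omega$ when $L$ is large. By (A1),
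\[
\eps_L:=\sum_{j\ge1,\ \theta_j\not\equiv0}\ \int_{B_j}n\,\ell^{-2}\longrightarrow0\quad(L\to\infty),\qquad\sum_{j\ge0}\int|\nabla\theta_j|^2n\le C\eps_L .
\]
\end{definition}

For real $\theta\in C_c^\infty(\Omega)$ we define the local energy
\[
q(\theta)=\inf\big\{\Tr_\hbar(h\,\theta\gamma\theta):\ 0\le\gamma\le1,\ n_\gamma=n\text{ on }\supp\theta\big\}.
\]

\begin{lemma}[Localization estimate]\label{lem:loc}
We have
\[
\sum_{j\ge0}q(\theta_j)-C\eps_L\hbar^2\le\cT-\int Un\le\sum_{j\ge0}q(\theta_j).
\]
\end{lemma}

\begin{proof}
If $n_\gamma=n$, the IMS formula gives
\[
\Tr_\hbar(h\gamma)=\sum_j\Tr_\hbar(h\,\theta_j\gamma\theta_j)-\hbar^2\sum_j\int|\nabla\theta_j|^2n,
\]
which yields the lower bound. If $\gamma_j$ is admissible for $q(\theta_j)$, then $\gamma=\sum_j\theta_j\gamma_j\theta_j$ satisfies $0\le\gamma\le1$ and $n_\gamma=n$. This yields the upper bound.
\end{proof}

Let $K\subset\Omega$ be compact. A \emph{reference potential} for $K$ is a function $\widetilde U\in C^\infty(\R^3)$ which equals $U$ in a fixed neighborhood of $K$ and equals $-1$ outside a compact set. Let $\widetilde h=-\hbar^2\Delta-\widetilde U$ and $\widetilde h_-=\max(-\widetilde h,0)$. The projection $P=\1(\widetilde h\le0)$ has finite rank and a smooth real kernel. On $K$ we define
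\begin{align*}
r&=n_P-n,\qquad\tau_{ij}(x)=\hbar^5\,\partial_{x_i}\partial_{y_j}P(x,y)\big|_{y=x},\\
\sigma(x)&=\hbar^3\,\widetilde h_-(x,x)-G-\hbar^2\Big(\frac16\Delta n-\frac19|\nabla\sqrt n|^2\Big).
\end{align*}
For $x\in K$ and $t_*\ge1$, let $\beta(x,t_*)$ be the measure of the set of $\omega\in\sS^2$ for which the trajectory of $|\xi|^2-\widetilde U$ starting at $(x,\sqrt{U(x)}\,\omega)$ returns to $x$ at some time $0<|t|\le t_*$.

\begin{lemma}[Local Weyl law]\label{lem:weyl}
{\rm(i)} For $\hbar\le\hbar_0$ we have on $K$
\[
|r|+\hbar|\nabla r|+\hbar^2|\nabla^2r|+\Big|\tau_{ij}-\frac15Un\,\delta_{ij}\Big|\le C\hbar,\qquad|\sigma|\le C\hbar^2.
\]
{\rm(ii)} For every $x\in K$ and $t_*\ge1$,
\[
\limsup_{\hbar\to0}\Big(\hbar^{-1}|r(x)|+\hbar^{-2}|\sigma(x)|\Big)\le C\Big(t_*^{-1}+\beta(x,t_*)^{1/2}\Big).
\]
The constant $C$ depends only on a positive lower bound for $U$ and on bounds for its derivatives in the fixed neighborhood of $K$. The number $\hbar_0$ depends in addition on bounds for the derivatives of $\widetilde U$ and on the size of the support of $\widetilde U+1$.
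\end{lemma}

Estimates of this kind are classical \cite{Hor68,Ivrii,SafVas,SogZel}. We derive this version in the appendix. It matters below that $C$ does not depend on the values of $\widetilde U$ far from $K$.

\section{Imposing the density}\label{sec:density}

The next lemma is the key estimate. It shows that the density constraint costs only $o(\hbar^2)$ as soon as $r=o(\hbar)$ in $L^2$.

\begin{lemma}[Cost of the constraint]\label{lem:constraint}
Let $\theta$ be supported in the interior of $K$. For $\hbar\le\hbar_0$,
\[
0\le q(\theta)+\Tr_\hbar(\theta^2\widetilde h_-)\le\hbar^2\int|\nabla\theta|^2n+C\hbar^2\big(\hbar^{-1}\|r\|_{L^2(K)}\big)^{1/2}.
\]
Here $C$ and $\hbar_0$ depend on the same quantities as in Lemma \ref{lem:weyl}, and also on $K$, on the $C^1$ norm of $\theta$ and on the distance from $\supp\theta$ to $\partial K$.
\end{lemma}

\begin{proof}
The lower bound holds because $\theta h\theta=\theta\widetilde h\theta\ge-\theta\widetilde h_-\theta$ and $0\le\gamma\le1$. We turn to the upper bound and write $\|r\|=\|r\|_{L^2(K)}$, so that $\|r\|\le C\hbar$.

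\proofstep (Change of variables)
Take $\zeta\in C_c^\infty(\R^3)$ supported in $K$ and equal to $1$ near $\supp\theta$. Take a smooth positive function $\widetilde n$ on $\R^3$ which equals $n$ on $K$ and is constant at infinity. For $0\le s\le1$ put
\[
n_s=\widetilde n+s\zeta r,\qquad w=-\nabla\Delta^{-1}(\zeta r),\qquad v_s=w/n_s .
\]
Then $\partial_sn_s+\operatorname{div}(n_sv_s)=0$. Hence the time-one flow $\Phi$ of $v_s$ is a diffeomorphism of $\R^3$ with $J\,n_1\circ\Phi=\widetilde n$, where $J=\det\nabla\Phi$.

By Lemma \ref{lem:weyl} we have $|r|\le C\hbar$ and $|\nabla r|\le C$, so $\|\zeta r\|_{C^{0,1/2}}\le C\hbar^{1/2}$. The Schauder and $L^2$ estimates for the Poisson equation give $\|w\|_{W^{1,\infty}}\le C\hbar^{1/2}$ and $\|w\|_{H^1}\le C\|r\|$. The same bounds hold for $v_s$, since $1/n_s$ and its gradient are bounded. Integrating the flow equation and its derivative, we find that $d=\Phi-{\rm id}$ satisfies
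\begin{equation}\label{eq:d}
\|d\|_{W^{1,\infty}}\le C\hbar^{1/2},\qquad\|d\|_{H^1}\le C\|r\|.
\end{equation}
In particular, for small $\hbar$,
\begin{equation}\label{eq:jac}
J\,(n+r)\circ\Phi=n\qquad\text{near }\supp\theta .
\end{equation}
The map $u\mapsto J^{1/2}u\circ\Phi$ is unitary. Let $\gamma$ be the projection obtained by conjugating $P$ with it. By \eqref{eq:jac}, $n_\gamma=n$ near $\supp\theta$, so $\gamma$ is admissible for $q(\theta)$.

\proofstep (Separation of the amplitude)
Let $u_1,\dots,u_m$ be a real orthonormal basis of the range of $P$. Let $e(x)\in\R^m$ be the unit vector in the direction of $(u_1(x),\dots,u_m(x))$, and put
\[
\Pi_{ij}=\hbar^2n_P\,\partial_ie\cdot\partial_je=\tau_{ij}-\hbar^2\,\partial_i\sqrt{n_P}\;\partial_j\sqrt{n_P}.
\]
Since $e\cdot\partial_ie=0$,
\begin{equation}\label{eq:split}
\Tr_\hbar(h\,\theta P\theta)=\int\theta^2(\tr\Pi-Un_P)+\hbar^2\int|\nabla(\theta\sqrt{n_P})|^2 .
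\end{equation}
The unit vector associated with $\gamma$ is $e\circ\Phi$. Thus \eqref{eq:split} holds for $\gamma$ with $n$ in place of $n_P$ and with
\[
\Pi'=J\,(\nabla\Phi)^{\sf T}\,(\Pi\circ\Phi)\,\nabla\Phi
\]
in place of $\Pi$. No second derivative of $\Phi$ appears. By Lemma \ref{lem:weyl}(i),
\[
\Pi_{ij}=\tfrac13\tau_0\,\delta_{ij}+O(\hbar),\qquad\tau_0:=\tfrac35Un=a\,n^{5/3},
\]
where the constant $a$ satisfies $\frac53an^{2/3}=U$.

\proofstep (Cancellation at first order)
We insert $\nabla\Phi=1+\nabla d$ and use $J^{2/3}=1+\frac23\operatorname{div}d+O(|\nabla d|^2)$. This gives
\begin{align*}
\tr\Pi'&=J\Big((\tr\Pi)\circ\Phi+\tfrac23(\tau_0\circ\Phi)\operatorname{div}d\Big)+O\big(\hbar|\nabla d|+|\nabla d|^2\big)\\
&=J^{5/3}\tau_0\circ\Phi+J\,(\tr\Pi-\tau_0)\circ\Phi+O\big(\hbar|\nabla d|+|\nabla d|^2\big).
\end{align*}
By \eqref{eq:jac}, the first term equals
\[
a\,(n-J\,r\circ\Phi)^{5/3}=\tau_0-J\,(Ur)\circ\Phi+O\big(\hbar|r\circ\Phi|+\hbar|d|\big).
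\]
Put $g=\tr\Pi-\tau_0-Ur$, which is $O(\hbar)$. Together with \eqref{eq:d} and $\|r\|\le C\hbar$, the last two formulas give
\[
\int\theta^2(\tr\Pi'-\tau_0)=\int\theta^2\,J\,g\circ\Phi+O(\hbar\|r\|)=\int\theta^2g+O(\hbar\|r\|).
\]
In the second equality we changed variables and used $\|\theta^2\circ\Phi^{-1}-\theta^2\|_{L^1}\le C\|r\|$. Equivalently,
\begin{equation}\label{eq:cancel}
\int\theta^2(\tr\Pi'-Un)=\int\theta^2(\tr\Pi-Un_P)+O(\hbar\|r\|).
\end{equation}

\proofstep (Conclusion)
Since $|\nabla r|\le C$, the last terms in \eqref{eq:split} for $P$ and for $\gamma$ differ by at most $C\hbar^2\|\zeta r\|_{H^1}$. Interpolating with $|\nabla^2r|\le C/\hbar$ gives $\|\zeta r\|_{H^1}\le C(\|r\|/\hbar)^{1/2}$. With \eqref{eq:cancel} we obtain
\[
q(\theta)\le\Tr_\hbar(h\,\theta P\theta)+C\hbar^2(\|r\|/\hbar)^{1/2}.
\]
Finally, $\theta h\theta=\frac12(\theta^2\widetilde h+\widetilde h\theta^2)+\hbar^2|\nabla\theta|^2$ implies
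\[
\Tr_\hbar(h\,\theta P\theta)=-\Tr_\hbar(\theta^2\widetilde h_-)+\hbar^2\int|\nabla\theta|^2(n+r),
\]
and the lemma follows.
\end{proof}

\section{Returning trajectories}\label{sec:loops}

Let $\phi^t$ be the Hamiltonian flow of $|\xi|^2-U(x)$ on
\[
\Sigma=\{(x,\xi):x\in\Omega,\ |\xi|^2=U(x)\}\cong\Omega\times\sS^2 .
\]
It preserves the measure $U^{1/2}\dd x\dd\omega$, and its trajectories are reparametrized geodesics of $\rho^{2/3}{\rm d}x^2$. Lemma \ref{lem:weyl} involves all trajectories which return to their starting point, not only the closed ones. The following observation goes back to Safarov; see \cite[Section 1.8]{SafVas}.

\begin{lemma}[Loops]\label{lem:loops}
Assume {\rm(A2)}. For almost every $(x,\xi)\in\Sigma$, the trajectory starting at $(x,\xi)$ never returns to $x$.
\end{lemma}

\begin{proof}
Let $\pi(x,\xi)=x$. Suppose that $\pi\phi^{t_1}(z_1)=\pi z_1$ with $t_1\ne0$, and let $v\ne0$ be the velocity at time $t_1$. Near $(z_1,t_1)$ the equation $(\pi\phi^t(z)-\pi z)\cdot v=0$ defines a smooth function $t(z)$. The map $R(z)=\phi^{t(z)}(z)$ preserves the restriction of the symplectic form to $\Sigma$. All loops near $(z_1,t_1)$ start in the set $S=\{\pi R=\pi\}$. Countably many such sets cover all loops, so it suffices to show that almost every point of $S$ is periodic.

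At almost every $z=(x,\xi)\in S$ we have ${\rm d}\pi\circ{\rm d}R={\rm d}\pi$. Write $R(z)=(x,\xi')$. A tangent vector $(0,\eta)$ with $\eta\perp\xi$ is then mapped to a vector $(0,\eta')$ with $\eta'\perp\xi'$. Every $y\in\R^3$ is the spatial component of a vector tangent to $\Sigma$, and ${\rm d}R$ preserves this component. Invariance of the symplectic form gives $\eta'\cdot y=\eta\cdot y$. Thus $\eta'=\eta$ for all $\eta\perp\xi$, and hence $\xi'=\pm\xi$. If $\xi'=-\xi$, time reversal shows that the velocity vanishes at time $t(z)/2$, which is impossible in $\Omega$. So $z$ is periodic.
\end{proof}

\begin{lemma}[Choice of the reference potential]\label{lem:reference}
Assume {\rm(A1)} and {\rm(A2)}. For every compact $K\subset\Omega$ and every $\eta>0$ there is a reference potential such that
\[
\limsup_{\hbar\to0}\Big(\hbar^{-1}\|r\|_{L^2(K)}+\hbar^{-2}\|\sigma\|_{L^1(K)}\Big)\le\eta .
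\]
\end{lemma}

\begin{proof}
Fix $t_*\ge1$. Take $L$ so large that $\theta_0=1$ on the fixed neighborhood of $K$, and choose $\widetilde U=U$ near $\supp\theta_0$. A trajectory which starts over $K$ and reaches $\{\theta_0=0\}$ within time $t_*$ satisfies
\[
\int_{|t|\le t_*}\Big|\frac{\rm d}{{\rm d}t}\theta_0(x(t))\Big|^2\dd t\ge\frac1{t_*},
\]
where we integrate over the times for which the trajectory is defined. We integrate this over the initial data and use invariance of the measure and $|\dot x|^2=4U$. It follows that these initial data have measure at most
\[
Ct_*^2\int|\nabla\theta_0|^2U^{3/2}\le Ct_*^2\eps_L .
\]
The other trajectories from $K$ are the same for $U$ and $\widetilde U$ up to time $t_*$. By Lemma \ref{lem:loops}, almost none of them returns. Therefore $\int_K\beta(x,t_*)\dd x\le C_Kt_*^2\eps_L$.

By Lemma \ref{lem:weyl} and the reverse Fatou lemma, the limit superior in the statement is at most $C_K(t_*^{-1}+t_*\eps_L^{1/2})$. We choose $t_*$ large and then $L$ large.
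\end{proof}

\section{Gradient correction: Proof of the expansion of $T$}\label{sec:kinetic}

\begin{proof}[Proof of \eqref{eq:goal}]
We estimate the terms in Lemma \ref{lem:loc}. The small pieces are treated by rescaling, as in \cite{IvrSig}.

\proofstep (Small pieces)
We claim that, uniformly in $j\ge1$, $L$ and $\hbar$,
\begin{equation}\label{eq:small}
\Big|q(\theta_j)+\int\theta_j^2G\Big|\le C\hbar^2\int_{B_j}n\,\ell^{-2}.
\end{equation}
Put $k_j=U(x_j)^{1/2}$, write $x=x_j+\ell_jy$ and divide $h$ by $k_j^2$. This gives a problem of the same form with semiclassical parameter $\hbar_j=\hbar/(k_j\ell_j)$, whose energies are to be multiplied by $k_j^5\ell_j^3$. By (A1), the rescaled potential is bounded below on $\{|y|\le1/2\}$, and it and the rescaled cutoff have uniformly bounded derivatives. We can thus use Lemmas \ref{lem:weyl}(i) and \ref{lem:constraint} with $K=\{|y|\le1/3\}$ and with constants $C,\hbar_0$ independent of $j$. If $\hbar_j\le\hbar_0$, they bound the left side of \eqref{eq:small} by $Ck_j^5\ell_j^3\hbar_j^2=C\hbar^2k_j^3\ell_j$, as claimed.

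If $\hbar_j>\hbar_0$, then $U\le C\hbar^2\ell^{-2}$ on $B_j$. Hence $\int\theta_j^2G$ and $\int\theta_j^2Un$ are bounded by the right side of \eqref{eq:small}. We have $q(\theta_j)\ge-\int\theta_j^2Un$. For an upper bound let $k_*=\sup_{B_j}U^{1/2}$ and use
\[
\gamma=f\,\1(-\hbar^2\Delta\le k_*^2)\,f,\qquad f=\1_{B_j}\,(U^{1/2}/k_*)^{3/2}\le1 .
\]
This operator is admissible, and it gives
\[
q(\theta_j)\le k_*^2\int\theta_j^2n+\hbar^2\int|\nabla(\theta_j\sqrt n)|^2 .
\]
So \eqref{eq:small} holds in this case too.

Taking $L=0$, for which $\theta_0=0$, we see that (A1) alone implies
\begin{equation}\label{eq:rough}
T(N\rho)=c_{\rm TF}N^{5/3}\int\rho^{5/3}+O(N).
\end{equation}

\proofstep (Main piece)
Fix $L$ and a compact set $K\subset\Omega$ containing $\supp\theta_0$ in its interior. We apply Lemma \ref{lem:constraint} with the reference potential of Lemma \ref{lem:reference}. Neither $q(\theta_0)$ nor the constant in Lemma \ref{lem:constraint} depends on this choice, so we may let $\eta\to0$ after $\hbar\to0$. This gives
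\[
\limsup_{\hbar\to0}\hbar^{-2}\Big|q(\theta_0)+\int\theta_0^2\Big(G+\frac{\hbar^2}6\Delta n-\frac{\hbar^2}9|\nabla\sqrt n|^2\Big)\Big|\le\int|\nabla\theta_0|^2n\le C\eps_L .
\]

\proofstep (Conclusion)
By (A1),
\[
\Big|\int\theta_0^2\Delta n\Big|=\Big|\int\nabla\theta_0^2\cdot\nabla n\Big|\le C\eps_L,\qquad\int(1-\theta_0^2)|\nabla\sqrt n|^2\le C\eps_L .
\]
We insert Steps 1 and 2 into Lemma \ref{lem:loc}. This proves \eqref{eq:goal} up to an additional error $C\eps_L\hbar^2$. Letting $L\to\infty$ finishes the proof.
\end{proof}

The statement of Theorem \ref{thm:kinetic} about wave functions is proved in Section \ref{sec:main}.

\section{Exchange estimates}\label{sec:exchange}

We now restore the spin and assume only (A1). We call a sequence of operators $0\le\gamma\le1$ on $L^2(\R^3;\C^2)$ \emph{semiclassical} if
\[
\varrho_\gamma=N\rho\qquad\text{and}\qquad\Tr(-\tfrac12\Delta\gamma)\le\Big(c_{\rm TF}\int\rho^{5/3}+o(1)\Big)N^{5/3}.
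\]
For $z\in\R^3$ let $\gamma_z$ be the operator with kernel $\hbar^3\gamma(z+\hbar x,z+\hbar y)$. It is unitarily equivalent to $\gamma$. Let
\[
P_z=\1\big(-\Delta\le(3\pi^2\rho(z))^{2/3}\big)
\]
be the Fermi sea of density $\rho(z)$. We will use Dirac's formula
\begin{equation}\label{eq:dirac}
\frac12\int\frac{|P_z(y,0)|^2}{|y|}\dd y=c_{\rm D}\,\rho(z)^{4/3},
\end{equation}
where $|\cdot|$ is the Hilbert-Schmidt norm of a $2\times2$ matrix.

\begin{lemma}[Convergence to the Fermi gas]\label{lem:fermi}
For a semiclassical sequence, $\Tr\gamma(1-\gamma)=o(N)$ and
\[
\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}\dd x\dd y\ge\Big(c_{\rm D}\int\rho^{4/3}-o(1)\Big)N^{4/3}.
\]
Every subsequence has a further subsequence along which $\gamma_z\to P_z$ strongly for almost every $z$.
\end{lemma}

\begin{proof}
Let $f(x,y)=\hbar^3\gamma(x+\hbar y/2,x-\hbar y/2)$. Then $\|f\|_{L^2}^2=\hbar^3\Tr\gamma^2\le1$. The Fourier transform of $f$ in $y$ is the Wigner function of $\gamma$. It has the same weak limits as the Husimi function, which is a matrix between $0$ and $1$ \cite{LioPau}. By the kinetic energy bound, such a limit $m(x,\xi)$ satisfies
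\[
\int\tr m(x,\xi)\frac{{\rm d}\xi}{(2\pi)^3}=\rho(x),\qquad\iint\frac{|\xi|^2}2\tr m\,\frac{{\rm d}x\dd\xi}{(2\pi)^3}\le c_{\rm TF}\int\rho^{5/3}.
\]
The bathtub principle forces $m=\1(|\xi|\le(3\pi^2\rho(x))^{1/3})$. So $f$ converges weakly to $P_x(y,0)$. This function has $L^2$ norm one, and hence the convergence is strong.

It follows that $\hbar^3\Tr\gamma^2\to1$, which is the first claim. The exchange integral equals $\frac12\hbar^{-4}\iint|f(x,y)|^2|y|^{-1}$, so the second claim follows from Fatou's lemma and \eqref{eq:dirac}.

Finally, $\gamma_z(x,y)=f(z+\hbar(x+y)/2,x-y)$. By continuity of translations in $L^2$, this converges to $P_z(x,y)$ in $L^2(\R^3_z\times B\times B)$ for every ball $B$. Along a subsequence we get $\gamma_z\to P_z$ weakly for almost every $z$. The convergence is strong because $\gamma_z^2\le\gamma_z$ and $P_z$ is a projection.
\end{proof}

The next lemma is a qualitative form of the correlation estimates of \cite{Bach,GraSol}.

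\begin{lemma}[Lower bound on the interaction]\label{lem:lower}
Every pure or mixed $N$-electron state with density $N\rho$ satisfies
\[
\langle W\rangle\ge N^2D(\rho,\rho)-CN^{4/3}.
\]
If the one-body density matrices form a semiclassical sequence, then $C$ can be replaced by $c_{\rm D}\int\rho^{4/3}+o(1)$.
\end{lemma}

\begin{proof}
Fix a nonzero radial function $0\le g\in C_c^\infty(\R^3)$, and put $X=g((\cdot-z)/R)$. As in \cite{FefLla},
\[
\frac1{|x-y|}=\int X(x)X(y)\dd\nu,\qquad{\rm d}\nu=c_g\,R^{-5}\dd z\dd R .
\]
Write $\dG(X)=\sum_iX(x_i)$. Then
\begin{equation}\label{eq:variance}
\langle W\rangle-N^2D(\rho,\rho)=\frac12\int\Big(\Var\dG(X)-N\int X^2\rho\Big)\dd\nu .
\end{equation}
The integrand is at least $-N\int X^2\rho$. It is also at least $-(N\int X\rho)^2$, since $\sum_{i\ne j}X(x_i)X(x_j)\ge0$. We use the first bound for $R>M\hbar$ and the second for $R<\hbar/M$. Since $\rho\in L^2$, these regions contribute at least $-CN^{4/3}(M^{-1}+M^{-2})$. The choice $M=1$ proves the first claim.

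For the second claim we pass to a subsequence as in Lemma \ref{lem:fermi}. Fix $z$ with $\gamma_z\to P:=P_z$, and let $R=s\hbar$ with $s$ fixed. In the variables defining $\gamma_z$ we have $X=g(\cdot/s)$. We claim that
\begin{equation}\label{eq:liminf}
\liminf_{N\to\infty}\Var\dG(X)\ge\|PX(1-P)\|_{\rm HS}^2 .
\end{equation}
We may assume that the variance stays bounded. Let $S=PS(1-P)$ have finite rank, and put $A=\dG(X)-\langle\dG(X)\rangle$ and $B=\dG(S)$. Write $S=\sum_k s_k|u_k\rangle\langle v_k|$ with normalized vectors and $Pv_k=0$. Then
\[
\langle B^*B\rangle^{1/2}\le\sum_k|s_k|\,\langle v_k,\gamma_zv_k\rangle^{1/2}\to0 .
\]
The inequality $\langle(A-B)(A-B^*)\rangle\ge0$ therefore gives
\[
\langle A^2\rangle\ge2\Re\langle[B,A]\rangle-\langle[B,B^*]\rangle-o(1).
\]
The two commutators are the second quantizations of the finite rank operators $[S,X]$ and $[S,S^*]$. So the right side converges to $2\Re\Tr(S(1-P)XP)-\|S\|_{\rm HS}^2$. Letting $S\to PX(1-P)$ proves \eqref{eq:liminf}.

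We apply Fatou's lemma to the variance in the region $M^{-1}\le s\le M$ of \eqref{eq:variance}. The other term has the same integral over $z$ as $\Tr(X^2P_z)$. Hence this region contributes at least
\[
-N^{4/3}\Big(\frac{c_g}2\iint\Tr(XP_zXP_z)\,\frac{{\rm d}z\dd s}{s^5}+o(1)\Big).
\]
Integrated over all $s>0$, the first term in the bracket equals $c_{\rm D}\int\rho^{4/3}$ by \eqref{eq:dirac}. It remains to let $M\to\infty$.
\end{proof}

For the upper bound we combine Lieb's variational principle \cite{Lieb81b} with a pairing of spins, as in \cite{Coleman}.

\begin{lemma}[Pure trial states]\label{lem:pure}
Let $\gamma_0=\sum_i\nu_i|u_i\rangle\langle u_i|$ be the spectral decomposition of an operator on $L^2(\R^3)$ with $0\le\gamma_0\le1$, trace $N/2$ and finite kinetic energy. If $N$ is odd, assume that three of the $\nu_i$ lie in $[1/4,3/4]$. Then there is a wave function $\Psi$ with density $\varrho=2\varrho_{\gamma_0}$ such that $\langle\Psi,H_0\Psi\rangle=\Tr(-\Delta\gamma_0)$ and
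\[
\langle\Psi,W\Psi\rangle\le D(\varrho,\varrho)-\iint\frac{|\gamma_0(x,y)|^2}{|x-y|}\dd x\dd y+C\big(\Tr\gamma_0(1-\gamma_0)\big)^{1/2}\big(\Tr(-\Delta\gamma_0)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \cite{Lieb81b}, any sequence $a_i\in[0,1]$ with integer sum $m$ is the diagonal of a projection of rank $m$ on $\ell^2$. The principal minors of this projection define a random $m$-element set $S$ with
\[
\mathbb P(i\in S)=a_i,\qquad\mathbb P(i,j\in S)\le a_ia_j\quad(i\ne j).
\]
If $N$ is even, we take $a_i=\nu_i$ and form the Slater determinant in which the orbitals in $S$ are doubly occupied.

If $N$ is odd, we may assume that $\nu_1,\nu_2\in[1/4,3/4]$ lie on the same side of $1/2$. Put $a=\nu_1+\nu_2-1/2\in[0,1]$. Since $2\nu_1$ lies between $1$ and $2a$, there is $p\in[0,1]$ with $p+2a(1-p)=2\nu_1$. With probability $p$ we put one electron with spin up in $u_1$, and we occupy doubly a random subset of $\{2,3,\dots\}$ with marginals $a,\nu_3,\nu_4,\dots$. With probability $1-p$ we do the same with $u_1,u_2$ exchanged and with spin down.

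In both cases we obtain determinants $\Xi_\alpha$ with probabilities $p_\alpha$. Their occupation numbers $o_i\in\{0,1,2\}$ satisfy $\mathbb Eo_i=2\nu_i$ and $\mathbb Eo_io_j\le4\nu_i\nu_j$ for $i\ne j$, except possibly for $\{i,j\}=\{1,2\}$ in the odd case. Two distinct $\Xi_\alpha$ differ in at least two spin orbitals or in the third component of their total spin. Hence
\[
\Psi=\sum_\alpha\pm\sqrt{p_\alpha}\;\Xi_\alpha
\]
has the required density and kinetic energy for any choice of signs. Averaging over independent signs, we find a choice with
\[
\langle\Psi,W\Psi\rangle\le\sum_\alpha p_\alpha\langle\Xi_\alpha,W\Xi_\alpha\rangle=\frac14\sum_{i\ne j}\mathbb E(o_io_j)(2D_{ij}-E_{ij})+\sum_i\mathbb P(o_i=2)D_{ii}.
\]
Here $D_{ij}\ge E_{ij}\ge0$ are the direct and exchange Coulomb integrals of $u_i$ and $u_j$, and $D_{ij}\le2\|\nabla u_i\|$ by Hardy's inequality. Using $\mathbb P(o_i=2)\le\nu_i$, we bound the right side by
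\[
\sum_{i,j}\nu_i\nu_j(2D_{ij}-E_{ij})+C\sum_i\nu_i(1-\nu_i)\|\nabla u_i\| .
\]
The exceptional pair is covered by the last sum, because $\nu_1(1-\nu_1)\ge3/16$. The first sum equals the first two terms in the statement, and the Cauchy-Schwarz inequality bounds the second sum.
\end{proof}

\section{The full functional: Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that (A1) implies
\begin{equation}\label{eq:reduction}
F(\rho_N)=N^{2/3}T(N\rho)+N^{7/3}D(\rho,\rho)-c_{\rm D}N^{5/3}\int\rho^{4/3}+o(N^{5/3}).
\end{equation}
Together with \eqref{eq:goal}, this is the theorem. By scaling, $F(\rho_N)$ is the infimum of $N^{2/3}\langle H_0\rangle+N^{1/3}\langle W\rangle$ over states with density $N\rho$. It is enough to prove \eqref{eq:reduction} along a subsequence of any given subsequence.

\proofstep (Upper bound)
Choose $0\le\gamma_0\le1$ on $L^2(\R^3)$ with density $N\rho/2$ and $\Tr(-\Delta\gamma_0)\le T(N\rho)+1$. By \eqref{eq:rough}, the sequence $\gamma_0\otimes1$ is semiclassical.

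We first arrange the eigenvalue condition of Lemma \ref{lem:pure}. By Lemma \ref{lem:fermi} there is $z\in\Omega$ such that $(\gamma_0)_z$ converges strongly to the spinless Fermi sea $P_z$ along a subsequence. Choose a three-dimensional space $Y\subset C_c^\infty(\R^3)$ with $\|(1-P_z)f\|\le\|f\|/10$ for $f\in Y$. Choose a real $\psi\in C_c^\infty(\R^3)$ which is linear, with a large slope, on the supports of these functions. Then $\|P_ze^{\pm i\psi}f\|\le\|f\|/10$ for $f\in Y$. With $\varphi=\psi((\cdot-z)/\hbar)$, put
\[
\gamma_1=\frac12\gamma_0+\frac14e^{i\varphi}\gamma_0e^{-i\varphi}+\frac14e^{-i\varphi}\gamma_0e^{i\varphi}.
\]
This operator lies between $0$ and $1$ and has the same density as $\gamma_0$. Its kinetic energy is larger by $\frac N4\int|\nabla\varphi|^2\rho=O(N^{2/3})$. For large $N$ we have $\|((\gamma_1)_z-\frac12)f\|<\frac14\|f\|$ for all nonzero $f\in Y$. So $\gamma_1$ has at least three eigenvalues in $[1/4,3/4]$.

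We apply Lemma \ref{lem:pure} to $\gamma_1$ and Lemma \ref{lem:fermi} to $\gamma_1\otimes1$. This gives a wave function with density $N\rho$ such that
\[
\langle H_0\rangle\le T(N\rho)+O(N^{2/3}),\qquad\langle W\rangle\le N^2D(\rho,\rho)-\Big(c_{\rm D}\int\rho^{4/3}-o(1)\Big)N^{4/3}.
\]
The upper bound in \eqref{eq:reduction} follows. Since $\langle H_0\rangle\ge T(N\rho)$ for every state with density $N\rho$, this also completes the proof of Theorem \ref{thm:kinetic}.

\proofstep (Lower bound)
Consider pure or mixed states with density $N\rho$ whose energy exceeds the corresponding infimum by at most one. By Step 1 and the first part of Lemma \ref{lem:lower}, they satisfy $\langle H_0\rangle\le T(N\rho)+O(N)$. By \eqref{eq:rough}, their one-body density matrices are semiclassical. The second part of Lemma \ref{lem:lower} and the bound $\langle H_0\rangle\ge T(N\rho)$ now give the lower bound in \eqref{eq:reduction}.
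\end{proof}

\section{Closed geodesics: Proof of Theorem \ref{thm:closed}}\label{sec:closed}

\begin{proof}[Proof of Theorem \ref{thm:closed} {\rm(i)}]
A Gaussian centered at the origin satisfies (A1) with $\ell=(2+|x|)^{-1}$. To check (A2) we may take $U=e^{-|x|^2}$. For angular momentum $0<\lambda<e^{-1/2}$, the angle between consecutive turning points is
\[
\Theta(\lambda)=\int\big(\lambda^{-2}e^{2s-e^{2s}}-1\big)^{-1/2}\dd s,\qquad s=\log|x|,
\]
where we integrate over the interval on which the bracket is positive. The function $\Theta$ is analytic, and it tends to $\pi/\sqrt2$ as $\lambda\to e^{-1/2}$. Hence $\Theta(\lambda)\in\pi\mathbb Q$ for at most countably many $\lambda$, and (A2) follows.

Now let $\rho$ satisfy (A1). Choose $\varphi_i\in C_c^\infty(\Omega)$ such that every function in $C_c^\infty(\Omega)$ is a $C^2$ limit of a subsequence with supports in a common compact set. Let $\varphi=\sum_ia_i\varphi_i$, with independent $a_i$ uniformly distributed in $[-\delta_i,\delta_i]$. If the $\delta_i>0$ decrease fast enough, then $\varphi$ has the required bounds and $e^\varphi\rho$ satisfies (A1). By Fubini's theorem, it suffices to show that for fixed $(x,\omega)$ the geodesic starting at $(x,\omega)$ is almost surely not closed.

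Suppose that it is closed for the parameter $a$, with minimal period $t_1$. It has finitely many self-intersections, so it passes only once through some short arc. Consider a perturbation of $\varphi$ supported near this arc, which vanishes on the curve and has a normal derivative of one sign. It acts as a forcing term in the normal Jacobi equation. If the arc is short enough, the resulting Jacobi field is nonzero when it leaves the arc, and hence also at time $t_1$.

Therefore the position and direction of return to a transversal plane through $x$ have a nonzero derivative with respect to some $a_i$. In a neighborhood of $a$, the parameters for which the geodesic closes with period near $t_1$ thus meet every line in the direction $a_i$ at most once. They form a null set. Countably many such neighborhoods cover all pairs $(a,t_1)$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed} {\rm(ii)}]
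Assumption (A1) holds with $\ell=(1-|x|)/2$. The quotient in the statement is invariant under dilations. We may therefore replace $N\rho$ by
\[
\varrho=\frac1{3\pi^2}(2m-|x|^2)_+^{3/2},\qquad m=(3N)^{1/3}.
\]
Direct integration gives
\[
\int|\nabla\sqrt\varrho|^2=\frac94m^2,\qquad\int\Big(m-\frac{|x|^2}2\Big)\varrho=c_{\rm TF}\int\varrho^{5/3}+\frac{m^4}{12}.
\]
The harmonic oscillator has eigenvalues $j+3/2$, with multiplicities $(j+1)(j+2)$ including spin. Hence
\[
T(\varrho)\ge\int\Big(m-\frac{|x|^2}2\Big)\varrho-\sum_{j\ge0}(j+1)(j+2)\Big(m-j-\frac32\Big)_+ .
\]
Let $N\to\infty$ in such a way that the distance from $m$ to $\mathbb Z+1/2$ tends to zero. The sum is then $m^4/12-5m^2/24+o(m^2)$, and the quotient is at least $5/54-o(1)$. The assertion about $F$ follows from \eqref{eq:reduction}.
\end{proof}

\section*{Appendix. The local Weyl law}

\begin{proof}[Proof of Lemma \ref{lem:weyl}]
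Fix $x\in K$. Let $b,b'$ be functions of $\xi$, each of which is a polynomial plus an element of $C_c^\infty(\R^3)$. Define a measure $\mu=\mu_{b,b'}$ on $(-\infty,1/2)$ by
\[
\int f\dd\mu=\hbar^3\big(b(-i\hbar\nabla)\,f(\widetilde h)\,b'(-i\hbar\nabla)^*\big)(x,x).
\]
Fix a cutoff $\zeta\ge0$ which equals $1$ near zero and is supported in $|\lambda|<\frac12\min(1,\inf_KU)$. For even $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$, put
\[
\chi_\delta(\lambda)=\frac1{2\pi\delta}\int\chi(t)e^{it\lambda/\delta}\dd t .
\]
We use two standard facts; see \cite{Hor68}, \cite[Chapter 4]{Ivrii} and \cite[Chapters 8--12]{DimSjo}.

\smallskip
\noindent{\it Functional calculus.} For $f\in C_c^\infty((-\infty,1/2))$ there is an asymptotic expansion $\int f\dd\mu\sim\sum_j\hbar^j\langle c_j,f\rangle$. The distributions $c_j$ depend only on $b,b'$ and the derivatives of $U$ at $x$, and they are smooth near $\supp\zeta$. We have
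\[
c_0(\lambda)=(2\pi)^{-3}\int\delta\big(\lambda-|\xi|^2+U(x)\big)\,b\,\overline{b'}\dd\xi .
\]
For $b=b'=1$, with $I(s)=(2\pi)^{-3}\int f(|\xi|^2-s)\dd\xi$, the expansion begins with
\begin{equation}\label{eq:WK}
I(U)+\hbar^2\Big(\frac16I''(U)\Delta U+\frac1{12}I'''(U)|\nabla U|^2\Big).
\end{equation}

\noindent{\it Propagation.} There is $t_0>0$, depending only on $U$ near $K$, such that no trajectory with energy in $\supp\zeta$ returns to $x$ for $0<|t|\le t_0$, and such that for $\delta=\hbar/t_0$
\[
\chi_\delta*(\zeta\mu)=\zeta c_0+O(\hbar),\qquad\chi_\delta*(\zeta\mu)\sim\sum_j\hbar^j\zeta c_j\quad\text{if }\chi=1\text{ near }0 .
\]
The remainders decay rapidly in $\lambda$. If no trajectory starting at $x$ with momentum in $\supp b\cup\supp b'$ returns to $x$ within time $t_*$, then the same holds with $\delta=\hbar/t_*$.

\smallskip
For fixed $b,b'$, the functional calculus and the short-time statement are uniform in $x\in K$ and over bounded families of reference potentials.

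\proofstep (Tauberian argument)
Let $\delta$ be one of the two values above, and let $\kappa_b$ be the value of $c_0(0)$ for the pair $(b,b)$. The measure $\mu_{b,b}$ is positive. Choosing $\chi$ with $\chi_\delta\ge0$, we have $(1+\lambda^2/\delta^2)^{-1}\le C(1+\lambda^2/\delta^2)^{-1}*\chi_\delta$, and therefore
\[
\int\frac{\zeta\dd\mu_{b,b}}{1+\lambda^2/\delta^2}\le C\delta\,(\kappa_b+o(1)).
\]
Let $f_0=\1_{(-\infty,0]}$ and $f_1=\max(-\lambda,0)$, and now take $\chi=1$ near $0$. For $s=0,1$,
\[
|f_s-f_s*\chi_\delta|\le C\delta^s(1+\lambda^2/\delta^2)^{-1}.
\]
We write
\[
f_s=(1-\zeta)f_s+\zeta\,(f_s*\chi_\delta)+\zeta\,(f_s-f_s*\chi_\delta).
\]
The first term is handled by the functional calculus, since $\widetilde h$ is bounded below. The second is handled by the propagation statement. For the third we use the Cauchy-Schwarz inequality for $\mu_{b,b'}$ and the two preceding bounds. The result is
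\begin{equation}\label{eq:tauber}
\Big|\int f_s\dd\mu_{b,b'}-\sum_{j\le s+1}\hbar^j\langle c_j,f_s\rangle\Big|\le C\delta^{s+1}\big(\sqrt{\kappa_b\kappa_{b'}}+o(1)\big).
\end{equation}

\proofstep (Proof of (i))
Take $\delta=\hbar/t_0$. With $s=0$ and monomials $b,b'$, \eqref{eq:tauber} gives
\[
\hbar^3(\hbar\partial_x)^\alpha(\hbar\partial_y)^{\alpha'}P(x,y)\big|_{y=x}=\int_{|\xi|^2\le U(x)}(i\xi)^\alpha(-i\xi)^{\alpha'}\frac{{\rm d}\xi}{(2\pi)^3}+O(\hbar).
\]
This implies the bounds on $r$ and $\tau$. It also implies the bounds on $\nabla r$ and $\nabla^2r$, since the leading terms cancel when we differentiate $P(x,x)$.

For $s=1$ and $b=b'=1$ we have $I(U)=U^{5/2}/(15\pi^2)=G$ and $I'(U)=n$. The coefficient of $\hbar^2$ in \eqref{eq:WK} is then
\[
\frac16\Delta n-\frac{|\nabla U|^2}{96\pi^2U^{1/2}}=\frac16\Delta n-\frac19|\nabla\sqrt n|^2,
\]
which gives the bound on $\sigma$. The values of $\widetilde U$ far from $K$ enter \eqref{eq:tauber} only through the term $o(1)$.

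\proofstep (Proof of (ii))
The momenta on the sphere $|\xi|^2=U(x)$ which return to $x$ within time $t_*$ form a closed set. Given $\eps>0$, we can therefore choose $b\in C_c^\infty(\R^3)$ with $0\le b\le1$, supported on momenta which do not return within time $t_*$, such that $\kappa_{1-b}\le C(\beta(x,t_*)+\eps)$. Write
\[
\mu_{1,1}=\mu_{b,b}+\mu_{b,1-b}+\mu_{1-b,b}+\mu_{1-b,1-b}.
\]
We apply \eqref{eq:tauber} with $\delta=\hbar/t_*$ to the first term and with $\delta=\hbar/t_0$ to the other three. The coefficients $c_j$ add up to those of $\mu_{1,1}$, for which $c_1=0$. Letting $\hbar\to0$ and then $\eps\to0$ proves (ii).
\end{proof}

\end{document}
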